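\documentclass[11pt,a4paper]{amsart}
\title{Cohomology endomorphisms and fixed points of flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,microtype,hyperref}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{eg}[equation]{Example}
\newtheorem{hyp}[equation]{Hypothesis}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
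\newcommand{\bn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Des}{\mathrm{Des}}

\makeatletter
\@namedef{subjclassname@2020}{\textup{2020} Mathematics Subject Classification}
\makeatother

\begin{document}
\subjclass[2020]{57T15, 55M20, 55S37, 14M15}
\begin{abstract}
The rational cohomology of a complex Grassmannian has long been conjectured to admit no graded endomorphisms besides those coming from the grading and from orthogonal complements. Glover-Homer~\cite{GH78} proved this in a stable range, and Hoffman~\cite{Hoffman} proved it for endomorphisms which are non-zero in degree two. In this paper, we prove the conjecture in full, and more generally classify the graded endomorphisms of the rational cohomology of every complex flag manifold. We deduce the conjectures of O'Neill and Glover-Homer describing which real, complex and quaternionic flag manifolds have the fixed point property. The proof uses extension of scalars to deform the cohomology ring to a ring of functions on a finite set.
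\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The cohomology ring of a manifold constrains its self-maps, and through the Lefschetz theorem it can force all of them to have fixed points. To exploit this one has to know every endomorphism of the ring. Even with a presentation in hand this is a non-linear problem, and the endomorphisms which are not invertible are particularly awkward, since Poincar\'e duality says little about them.

In the first part of this paper, we give a method for studying homomorphisms into $H^*(G/H)$, where $H$ is a subgroup of maximal rank in a compact Lie group $G$. In the second part we apply it to flag manifolds, where it gives a complete answer. We begin by describing the problems that we solve.

\subsection{Maps between flag manifolds}
Let $\KK$ be $\R$, $\CC$ or $\HH$, and let $\bn=(n_1,\ldots,n_s)$ be a sequence of $s\geq 2$ positive integers with sum $n$. The flag manifold $F_\KK(\bn)$ is the space of orthogonal decompositions $\KK^n=V_1\oplus\cdots\oplus V_s$ with $\dim V_a=n_a$. When $s=2$ it is a Grassmannian. For a commutative ring $\Bbbk$, Borel~\cite{Borel} identified $H^*(F_\CC(\bn);\Bbbk)$ with
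\[
A(\bn;\Bbbk)=\Bbbk[\,c_{a,j} \mid 1\leq a\leq s,\ 1\leq j\leq n_a\,]\big/\big(c_1(t)\cdots c_s(t)=1\big).
\]
Here $c_a(t)=1+c_{a,1}t+\cdots+c_{a,n_a}t^{n_a}$ is the Chern polynomial of the $a$th tautological bundle, and the relation is imposed on each coefficient of $t$. We give $c_{a,j}$ \emph{weight} $j$.

The study of the endomorphisms of these rings goes back to O'Neill~\cite{ONeill} and Glover-Homer~\cite{GH78}. For the Grassmannian $\Gr_k(\CC^n)$ with $2k\leq n$, the conjecture is that every rational endomorphism multiplies weight $j$ by $\lambda^j$ for some $\lambda$, possibly followed by the exchange of the two bundles if $n=2k$. Glover-Homer proved this when $n$ is at least about $2k^2$, and also treated small values of $k$. The automorphisms were determined by Brewster and Homer~\cite{BrewsterHomer}, and Hoffman~\cite{Hoffman} dealt with all endomorphisms which are non-zero in weight one. What remained was to show that an endomorphism which vanishes in weight one vanishes in all positive weights. Reiner-Tudose~\cite{ReinerTudose} proposed a series of combinatorial conjectures which would imply this.

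For other flag manifolds there is a second family of endomorphisms, found by Glover-Homer~\cite{GH81}, which factor through the cohomology of a projective space. They classified the endomorphisms for a special class of flag manifolds. For complete flags see Papadima~\cite{Papadima} and Duan-Zhao~\cite{DuanZhao}, and for automorphisms see Shiga-Tezuka~\cite{STaut}.

Our main theorem says that there are no further families. It applies just as well to maps between two different flag manifolds. We write $c'_b(t)$ for the Chern polynomials in the source ring, and call a graded homomorphism \emph{trivial} if it vanishes in all positive weights.

\begin{thm}\label{thm:main}
Let $\bfm=(m_1,\ldots,m_{s'})$ and $\bn=(n_1,\ldots,n_s)$ have sums $m\leq n$. Let $\Bbbk$ be a subfield of $\CC$, assumed to lie in $\R$ if $n=4$. Suppose that $\phi\colon A(\bfm;\Bbbk)\to A(\bn;\Bbbk)$ is a non-trivial homomorphism of graded $\Bbbk$-algebras. Then $m=n$, and $\phi$ has one of the following forms.
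\begin{enumerate}
\item \emph{Adams type.} There are $\lambda\in\Bbbk^\times$ and a function $\pi\colon\{1,\ldots,s\}\to\{1,\ldots,s'\}$ with $\sum_{\pi(a)=b}n_a=m_b$, such that
\[\phi(c'_b(t))=\prod_{\pi(a)=b}c_a(\lambda t)\quad\text{for all $b$.}\]
\item \emph{Projective type.} There are an index $a$ with $n_a=1$, and polynomials $g_b\in\Bbbk[t]$ of degree $m_b$ with $g_b(0)=1$ and $\prod_b g_b\in 1+\Bbbk^\times t^n$, such that
\[\phi(c'_b(t))=g_b(c_{a,1}t)\quad\text{for all $b$.}\]
\end{enumerate}
Conversely, each of these formulas defines a homomorphism.
\end{thm}

\begin{cor}\label{cor:grassmannian}
Let $\phi$ be a graded endomorphism of $H^*(\Gr_k(\CC^n);\Q)$, where $0<k<n$. There is $\lambda\in\Q$ such that either $\phi(c_{1,j})=\lambda^jc_{1,j}$ for all $j$, or $n=2k$ and $\phi(c_{1,j})=\lambda^jc_{2,j}$ for all $j$.
\end{cor}

\begin{rem}
The condition on $\Bbbk$ when $n=4$ cannot be dropped. The intersection form on $H^4(\Gr_2(\CC^4);\CC)$ has rank two, so there is a class $y\neq 0$ with $y^2=0$. Sending the two Chern polynomials to $1\pm yt^2$ gives an endomorphism which is of neither type.
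\end{rem}

The assertion that $m=n$ is a special case of a result about all simple groups. It was proved for certain pairs of Grassmannians by Chakraborty-Sankaran~\cite{ChakrabortySankaran}.

\begin{thm}\label{thm:coxeter}
Let $G$ and $G'$ be connected compact Lie groups with simple Lie algebras, and let $H\leq G$ and $H'\leq G'$ be connected subgroups of maximal rank. If the Coxeter number of $G'$ is smaller than that of $G$, then every map $G/H\to G'/H'$ is zero on reduced rational cohomology.
\end{thm}

\subsection{The fixed point property}
A space has the \emph{fixed point property} if each of its continuous self-maps has a fixed point. O'Neill~\cite{ONeill} conjectured that $\Gr_k(\CC^n)$ has this property exactly when $n\neq 2k$ and $k(n-k)$ is even. Glover-Homer~\cite{GH82} gave a necessary condition for an arbitrary real, complex or quaternionic flag manifold to have it. They conjectured that their condition is sufficient, and verified this in some cases. We prove their conjecture, which contains that of O'Neill.

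\begin{thm}\label{thm:fpp}
\leavevmode
\begin{enumerate}
\item For $\KK=\R$ or $\CC$, the manifold $F_\KK(\bn)$ has the fixed point property if and only if $n_1,\ldots,n_s$ are distinct and at most one of them is odd.
\item The manifold $F_\HH(\bn)$ has the fixed point property if and only if $n_1,\ldots,n_s$ are distinct.
\end{enumerate}
\end{thm}

\subsection{Outline of the method}
Our setup resembles Williamson's description of change of groups~\cite{Williamson}. He shows that restriction of free rational $G$-spectra to $H$ is modelled by extension of scalars $\theta_*$ along $\theta\colon H^*BG\to H^*BH$. When the ranks agree, $H^*BH$ is free over $H^*BG$ and the functor need not be derived~\cite[Theorem 1.4, \S 11.2]{Williamson}. The passage from cohomology to a strictly commuting square of rings is made by lifting polynomial generators along a surjection~\cite[\S 10]{Williamson}. Similar algebra appears below, but no spectra will be needed.

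The ring $H^*(G/H)$ is the value of $\theta_*$ on the residue field of $H^*BG$. We apply $\theta_*$ instead to the quotient of $H^*BG$ in which the generator of highest degree survives. By freeness the result is a flat deformation of $H^*(G/H)$, and it is the coordinate ring of a finite union of lines. As only the last relation has been deformed, the homomorphisms we are interested in lift to it.

For $G=U(n)$ the lines are spanned by the orderings of the $n$th roots of unity. A non-trivial homomorphism then becomes a rule which assigns a partition of the roots of unity to each ordering. This finite model has a symmetry which is invisible in cohomology, namely complex conjugation of the values of a function. We use it to show that the rule is given by multilinear polynomials with values in $\{0,1\}$, and we classify these by an argument with cross-ratios. For Theorem~\ref{thm:fpp} we then list the endomorphisms of trace zero, and use a Steenrod operation and an Euler class to show that no self-map induces one.

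Several ingredients are known in other contexts. The lines come from the regular eigenvectors of Coxeter elements~\cite{Springer}, and the ideal generated by all but the last invariant was used by Shiga-Tezuka~\cite{STfib} to study derivations of $H^*(G/H)$. For a Grassmannian our deformation is the small quantum cohomology ring~\cite{SiebertTian}, and our use of conjugation was suggested by the duality of that ring described by Postnikov~\cite{Postnikov}. We also rely on the descent basis of Garsia-Stanton~\cite{GarsiaStanton}, and on a result of Ellis-Friedgut-Pilpel~\cite{EFP} about Boolean functions on symmetric groups.

\subsection{Conventions}
Cohomology has complex coefficients unless others are displayed. Rings are graded by weight, which is half the cohomological degree except where stated in Section~\ref{sec:fixed}. Homomorphisms are unital and preserve weights. Subgroups of Lie groups are closed. We write $\mu_n$ for the group of complex $n$th roots of unity, $\Sigma_n$ for the symmetric group and $e_j$ for the $j$th elementary symmetric polynomial.

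\part{The general setup}
\section{Change of groups}\label{sec:change}
In this section we construct the deformation of $H^*(G/H)$ and explain how to lift homomorphisms to it.

\subsection{Extension of scalars}
Let $G$ be a connected compact Lie group with maximal torus $T$ and Weyl group $W$. Let $H$ be a connected subgroup containing $T$, with Weyl group $W_H$. We regard $S=H^*BT$ as the ring of polynomial functions on the complexified Lie algebra $\mathfrak{t}$ of $T$. We recall the following facts from~\cite{Borel} and~\cite[Chapter 3]{Humphreys}. The map $\theta\colon H^*BG\to H^*BH$ is the inclusion
\[S^W=\CC[f_1,\ldots,f_r]\subseteq S^{W_H}\]
of one polynomial ring in another, and it makes $S^{W_H}$ a free $S^W$-module of rank $|W:W_H|$. Writing $\theta_*=H^*BH\otimes_{H^*BG}-$, we have $H^*(G/H)=\theta_*\CC$. We order the homogeneous generators $f_j$ by increasing weight, and write $h$ for the weight of $f_r$.

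\begin{hyp}\label{hyp:simple}
Either $G=U(n)$ with $n\geq 2$, or the Lie algebra of $G$ is simple.
\end{hyp}

Under this hypothesis $h$ is the Coxeter number, and $f_1,\ldots,f_{r-1}$ have weight less than $h$. A Coxeter element of $W$ has an eigenvector $v\in\mathfrak{t}$ whose eigenvalue is a primitive $h$th root of unity and whose stabilizer in $W$ is trivial; see~\cite[3.16--3.19]{Humphreys} and~\cite[\S 4]{Springer}. Invariance and homogeneity give $f_j(v)=0$ for $j<r$. Since the only common zero of all the $f_j$ is the origin, $f_r(v)\neq 0$. We call $\Omega=Wv$ the \emph{Coxeter orbit}.

\begin{eg}\label{eg:orbits}
For $G=U(n)$ we have $f_j=e_j(x_1,\ldots,x_n)$ and $h=n$. We take $\Omega$ to be the set of vectors $(x_1,\ldots,x_n)$ which list each element of $\mu_n$ exactly once. For $G=SO(2m+1)$ we have $f_j=e_j(x_1^2,\ldots,x_m^2)$ and $h=2m$. In both cases, all coordinates of all points of $\Omega$ are non-zero.
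\end{eg}

\subsection{The deformation}
We assume Hypothesis~\ref{hyp:simple} for the rest of this section, and set
\[B_H=\theta_*\big(H^*BG/(f_1,\ldots,f_{r-1})\big)=S^{W_H}/(f_1,\ldots,f_{r-1}).\]
Each element of $B_H$ defines a $W_H$-invariant function on $\Omega$.

\begin{prop}\label{prop:deformation}
\leavevmode
\begin{enumerate}
\item The quotient map $B_H\to H^*(G/H)$ is bijective in weights less than $h$, and its kernel in weight $h$ is spanned by $f_r$.
\item A homogeneous element of $B_H$ which vanishes on $\Omega$ is zero.
\end{enumerate}
\end{prop}
\begin{proof}
The kernel of the quotient map is $f_rB_H$, which gives (1). Taking $W_H$-invariants is exact, so $B_H$ is a subring of $B_T$, and it suffices to prove (2) for $H=T$.

The ring $B_T$ is free of rank $|W|$ over $\CC[f_r]$. Therefore $B_T/(f_r-f_r(v))$ has dimension $|W|$. It surjects onto the ring of functions on $\Omega$, which has the same dimension, so the two rings are isomorphic. An element which vanishes on $\Omega$ is thus of the form $(f_r-f_r(v))y$. If $y\neq 0$, this product has non-zero components in two different weights: one is $-f_r(v)$ times the lowest component of $y$, and the other is $f_r$ times the highest. Hence it is not homogeneous.
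\end{proof}

\begin{rem}\label{rem:values}
It follows that a class in $H^*(G/H)$ of weight less than $h$ has well defined values on $\Omega$, and is zero if and only if they all vanish.
\end{rem}

\subsection{Lifting homomorphisms}\label{sec:lifting}
Let $G'$ be any connected compact Lie group, $H'$ a connected subgroup of maximal rank, and $\phi\colon H^*(G'/H')\to H^*(G/H)$ a homomorphism. Since $H^*BH'$ is a polynomial ring, we can choose preimages of the images of its generators to obtain a homomorphism
\[\widetilde\phi\colon H^*BH'\to B_H\]
covering $\phi$. By Proposition~\ref{prop:deformation}(1), it sends each generator of $H^*BG'$ of weight less than $h$ to zero, and each generator of weight $h$ to a scalar multiple of $f_r$.

\begin{prop}\label{prop:vanishing}
If all the generators of $H^*BG'$ have weight less than $h$, then $\phi$ is trivial.
\end{prop}
\begin{proof}
In this case $\widetilde\phi$ factors through $H^*(G'/H')$, in which every element of positive weight is nilpotent. By Proposition~\ref{prop:deformation}(2), a homogeneous nilpotent element of $B_H$ is zero.
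\end{proof}

\section{Functions on the Coxeter orbit}\label{sec:functions}
In this section we take $G=U(n)$, so that $\Omega\subseteq\CC^n$ is the set of orderings of $\mu_n$. The group $\Sigma_n$ acts freely and transitively on $\Omega$ by permuting the coordinates. We will pass through three successively smaller classes of functions on this set.

\begin{defn}
A function $\Omega\to\CC$ is \emph{multilinear} if it is the restriction of a polynomial which has degree at most one in each variable. It is \emph{additive} if it has the form $\sum_i\gamma_i(x_i)$ for some functions $\gamma_i\colon\mu_n\to\CC$. A \emph{cell} is a subset of $\Omega$ of the form
\[E(i,\zeta)=\{x\in\Omega\mid x_i=\zeta\}.\]
\end{defn}

The additive functions are the linear combinations of the indicator functions of cells. We think of the pairs $(i,\zeta)$ as the entries of a square array, with rows indexed by $i$ and columns by $\zeta$.

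\subsection{Complex conjugation}
For $\sigma\in\Sigma_n$ let $\Des(\sigma)=\{i<n\mid\sigma(i)>\sigma(i+1)\}$, and define
\[
a_\sigma=\prod_{i\in\Des(\sigma)}x_{\sigma(1)}\cdots x_{\sigma(i)}
\qquad\text{and}\qquad
b_\sigma=\prod_{i\in\Des(\sigma)}x_{\sigma(i+1)}\cdots x_{\sigma(n)}.
\]
We need the following explicit form of the freeness of $H^*BT$ over $H^*BU(n)$.

\begin{thm}[{\cite{GarsiaStanton}}]\label{thm:descent}
The monomials $a_\sigma$ for $\sigma\in\Sigma_n$ form a basis of $\CC[x_1,\ldots,x_n]$ as a module over the ring of symmetric polynomials.
\end{thm}

The $b_\sigma$ form such a basis too. Indeed, if $w_0(i)=n+1-i$, then $b_\sigma$ is obtained from $a_{w_0\sigma w_0}$ by reversing the order of the variables.

\begin{prop}\label{prop:conjugation}
Let $u\colon\Omega\to\CC$ be a function and let $0\leq j\leq n$. Suppose that $u$ is the restriction of a polynomial of degree at most $j$, and that its complex conjugate $\overline{u}$ is the restriction of a polynomial of degree at most $n-j$. Then $u$ is multilinear.
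\end{prop}
\begin{proof}
Symmetric polynomials are constant on $\Omega$. By Theorem~\ref{thm:descent}, a polynomial of degree at most $d$ therefore agrees on $\Omega$ with a linear combination of those $a_\sigma$ which have degree at most $d$. Every function on $\Omega$ is polynomial and $|\Omega|=n!$, so the $a_\sigma$ restrict to a basis of the space of functions. The same statements hold for the $b_\sigma$.

On $\Omega$ we have $\overline{x_i}=x_i^{-1}$ and $x_1\cdots x_n=(-1)^{n-1}$, and hence $\overline{a_\sigma}=\pm b_\sigma$ with a sign depending only on $\sigma$. Write $u=\sum u_\sigma a_\sigma$, so that $\overline u=\sum\pm\overline{u_\sigma}\,b_\sigma$. If $u_\sigma\neq 0$, then uniqueness of the two expansions gives $\deg a_\sigma\leq j$ and $\deg b_\sigma\leq n-j$. Since
\[\deg a_\sigma+\deg b_\sigma=n\,|\Des(\sigma)|,\]
the permutation $\sigma$ has at most one descent, and so $a_\sigma$ is squarefree.
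\end{proof}

\subsection{Second differences}
Four distinct points of $\CC P^1$ are called \emph{harmonic} if their cross-ratio lies in $\{-1,2,\frac12\}$. This does not depend on their order and is preserved by M\"obius transformations. If one of the points is $\infty$, it says that one of the other three is the midpoint of the remaining two.

\begin{lem}\label{lem:five}
A set of five points of $\CC P^1$ has at least two subsets of size four which are not harmonic.
\end{lem}
\begin{proof}
If not, one of the points has the property that all four of the subsets containing it are harmonic. Move this point to $\infty$. Any three of the other points then form an arithmetic progression, so after an affine change of coordinate these points are $0,1,2,d$. The triple $\{0,1,d\}$ gives $d\in\{-1,\frac12\}$, whereas the triple $\{1,2,d\}$ gives $d\in\{\frac32,3\}$.
\end{proof}

\begin{prop}\label{prop:additive}
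Suppose that $n\neq 4$. A multilinear function $\chi\colon\Omega\to\{0,1\}$ is additive.
\end{prop}
\begin{proof}
Choose a multilinear polynomial representing $\chi$. Its antisymmetrization in any three variables is multilinear and divisible by their Vandermonde determinant, and is therefore zero.

We claim that for distinct indices $i,j,k,l$, the function
\[D=\big(1-(i\,j)\big)\big(1-(k\,l)\big)\chi\]
is zero on $\Omega$. There is nothing to prove if $n\leq 3$, so let $n\geq 5$. By multilinearity
\[D=(x_i-x_j)(x_k-x_l)R\]
where $R$ is a multilinear polynomial in the other $n-4$ variables. Assign distinct elements of $\mu_n$ to those variables, and let $\alpha,\beta,\gamma,\delta$ be the four unused roots. Suppose that the resulting value of $R$ is non-zero. Then
\[
R(\alpha-\beta)(\gamma-\delta),\qquad R(\alpha-\gamma)(\beta-\delta),\qquad R(\alpha-\delta)(\beta-\gamma)
\]
are non-zero values of $D$ on $\Omega$, so they lie in $\{\pm1,\pm2\}$. The second is the sum of the other two, so the ratio of the first to the second is $-1$, $2$ or $\frac12$. This ratio is a cross-ratio of $\alpha,\beta,\gamma,\delta$. Hence $R$ vanishes whenever the four unused roots are not harmonic.

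Now assign distinct roots to all but one of the variables of $R$. This leaves an affine function of the last variable, and five roots to choose from. By Lemma~\ref{lem:five} the function vanishes at two of them, and so at all five. This proves the claim.

Let $M$ be the representation of $\Sigma_n$ spanned by the translates of $\chi$. Each translate is again multilinear with values in $\{0,1\}$. Therefore $M$ is annihilated by the antisymmetrizer of the symmetric group on any three letters, and by that of the group generated by any two disjoint transpositions. The irreducible representation indexed by a partition is not annihilated by the antisymmetrizer of a column group of that shape, and hence not by the antisymmetrizer of any subgroup of the column group. So a partition occurring in $M$ has at most two rows, and its second row has length at most one. Only $(n)$ and $(n-1,1)$ remain.

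These are the constituents of the permutation representation $\CC^n$. Their isotypic components in the regular representation are spanned by the matrix coefficients of $\CC^n$, which are the indicator functions of the cells. Thus $\chi$ is additive.
\end{proof}

\subsection{Unions of cells}
The next lemma is due to Ellis-Friedgut-Pilpel~\cite{EFP}. We include a proof for convenience.

\begin{lem}\label{lem:cells}
A non-constant additive function $\chi\colon\Omega\to\{0,1\}$ is the indicator function of a disjoint union of cells.
\end{lem}
\begin{proof}
The cells in any one row or column partition $\Omega$. We may therefore write $\chi(x)=c+\sum_i\gamma(i,x_i)$, where $\gamma$ vanishes on the row $i=1$ and the column $\zeta=1$. Given $i\neq 1$ and $\zeta\neq 1$, choose $x$ with $x_1=1$ and $x_i=\zeta$. Then $\gamma(i,\zeta)=\chi(x)-\chi((1\,i)x)$, so $\gamma$ is an integer matrix.

Egerv\'ary's duality theorem for the assignment problem~\cite[Chapter 17]{Schrijver} provides integers $u_i$ and $v_\zeta$ such that
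\[u_i+v_\zeta\leq\gamma(i,\zeta)\ \text{ for all $i,\zeta$}\qquad\text{and}\qquad\sum_iu_i+\sum_\zeta v_\zeta=\min_{x\in\Omega}\sum_i\gamma(i,x_i).\]
The minimum is $-c$, because $\chi$ takes the value $0$. Hence $\chi$ is the linear combination of the indicator functions of the cells with the non-negative integer coefficients $\gamma(i,\zeta)-u_i-v_\zeta$. As $\chi\leq 1$, the cells which occur have coefficient $1$ and are pairwise disjoint.
\end{proof}

\begin{prop}\label{prop:rowcolumn}
Let $\kappa$ be a non-constant function on $\Omega$ each of whose fibres has an additive indicator function. Then one of the following holds:
\begin{enumerate}
\item there is $\zeta_0\in\mu_n$ such that $\kappa(x)$ depends only on the index $i$ for which $x_i=\zeta_0$;
\item there is an index $i$ such that $\kappa(x)$ depends only on $x_i$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:cells}, we can partition $\Omega$ into cells on each of which $\kappa$ is constant. If $i\neq i'$ and $\zeta\neq\zeta'$, then $E(i,\zeta)$ meets $E(i',\zeta')$. So any two cells of the partition share a row or a column. If two of them share a row, then any third lies in that row, since it cannot share a column with both. The same holds with rows and columns exchanged. The partition therefore consists of a single column or a single row, and these are the two cases in the statement.
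\end{proof}

\part{Maps of flag manifolds}
\section{The classification of homomorphisms}\label{sec:classification}
In this section we determine the homomorphisms $\phi\colon A(\bfm;\CC)\to A(\bn;\CC)$, where $\bfm$ and $\bn$ have the same sum $n$.

\subsection{Partitions of the roots of unity}
Let $G=G'=U(n)$, $H=\prod_aU(n_a)$ and $H'=\prod_bU(m_b)$. Divide $\{1,\ldots,n\}$ into consecutive blocks $I_a$ of sizes $n_a$, so that $c_a(t)=\prod_{i\in I_a}(1+x_it)$ and $W_H$ is the group of permutations preserving each block.

Choose a lift $\widetilde\phi$ as in Section~\ref{sec:lifting}. The coefficients of $\prod_bc'_b(t)$ are the generators of $H^*BG'$, so there is $\nu\in\CC$ such that
\[\prod_b\widetilde\phi(c'_b(t))=1+\nu e_nt^n\]
in $B_H[t]$. For $x\in\Omega$, let $u_b(x;t)\in\CC[t]$ be obtained by evaluating the coefficients of $\widetilde\phi(c'_b(t))$ at $x$. It has constant term $1$ and degree at most $m_b$. By Proposition~\ref{prop:deformation}(2), these polynomials determine $\phi$.

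If $\nu=0$, then each $u_b(x;t)$ is a unit of $\CC[t]$ and so equals $1$, which means that $\phi$ is trivial. From now on we assume that $\phi$ is non-trivial, and we choose $\rho\in\CC^\times$ with $\rho^n=\nu$. Then
\[\prod_bu_b(x;t)=\prod_{\zeta\in\mu_n}(1+\rho\zeta t).\]
By unique factorization, each $x\in\Omega$ determines a partition $\mu_n=\coprod_bZ_b(x)$ such that
\begin{equation}\label{eq:partition}
u_b(x;t)=\prod_{\zeta\in Z_b(x)}(1+\rho\zeta t).
\end{equation}
Comparing degrees shows that $|Z_b(x)|=m_b$. The sets $Z_b(x)$ are unchanged when $W_H$ acts on $x$. Since $\widetilde\phi$ preserves weights, we have $u_b(\eta x;t)=u_b(x;\eta t)$ for $\eta\in\mu_n$, and so $Z_b(\eta x)=\eta Z_b(x)$.

Define $\kappa(x)$ to be the index $b$ for which $1\in Z_b(x)$. The function $\kappa$ is $W_H$-invariant, and it determines the partitions by the formula
\begin{equation}\label{eq:recover}
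Z_b(x)=\{\zeta\in\mu_n\mid\kappa(\zeta^{-1}x)=b\}.
\end{equation}
In particular $\kappa$ takes every value $b$, so it is not constant.

\subsection{Additivity}
Write $\chi_b$ for the indicator function of $\kappa^{-1}(b)$, and consider the power sums
\[q_{b,j}(x)=\sum_{\zeta\in Z_b(x)}\zeta^j.\]
By~(\ref{eq:partition}), the function $\rho^jq_{b,j}$ is given by the image under $\widetilde\phi$ of the $j$th Newton polynomial in the coefficients of $c'_b(t)$. Therefore $q_{b,j}$ is the restriction of a homogeneous polynomial of degree $j$. Since the elements of $Z_b(x)$ are $n$th roots of unity, we also have
\begin{equation}\label{eq:fourier}
\overline{q_{b,j}}=q_{b,n-j}\qquad\text{and}\qquad\chi_b=\frac1n\sum_{j=0}^{n-1}q_{b,j}.
\end{equation}

\begin{lem}\label{lem:general}
If $n\neq 4$, then each $\chi_b$ is additive.
\end{lem}
\begin{proof}
The first equation in~(\ref{eq:fourier}) and Proposition~\ref{prop:conjugation} show that $q_{b,j}$ is multilinear for $0\leq j<n$. By the second equation $\chi_b$ is multilinear, and Proposition~\ref{prop:additive} applies.
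\end{proof}

The remaining case is a short calculation, which we give in Appendix~\ref{sec:appendix}.

\begin{lem}\label{lem:four}
If $n=4$ and $\phi$ is defined over $\R$, then each $\chi_b$ is additive.
\end{lem}

\subsection{Identifying the homomorphism}
The two cases of Proposition~\ref{prop:rowcolumn} account for the two types in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:complex}
Let $\phi\colon A(\bfm;\CC)\to A(\bn;\CC)$ be non-trivial, and defined over $\R$ if $n=4$. Then $\phi$ is of Adams type or of projective type, with complex parameters.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:general} and~\ref{lem:four}, we may apply Proposition~\ref{prop:rowcolumn} to $\kappa$.

Suppose first that $\kappa(x)$ depends only on the position of $\zeta_0$ in $x$. By $W_H$-invariance, it depends only on the block $I_a$ containing this position, and we write $\pi(a)$ for its value. Formula~(\ref{eq:recover}) becomes
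\[Z_b(x)=\{\zeta_0^{-1}x_i\mid i\in I_a\text{ for some $a$ with }\pi(a)=b\}.\]
Counting elements gives $m_b=\sum_{\pi(a)=b}n_a$. Put $\lambda=\rho\zeta_0^{-1}$. By~(\ref{eq:partition}), the coefficients of $\widetilde\phi(c'_b(t))$ and of $\prod_{\pi(a)=b}c_a(\lambda t)$ agree on $\Omega$, so they are equal. Thus $\phi$ is of Adams type.

Now suppose that $\kappa(x)=\kappa_0(x_i)$ for some function $\kappa_0$. If the block $I_a$ containing $i$ had another element $j$, then $W_H$-invariance would give $\kappa_0(x_i)=\kappa_0(x_j)$ for all $x\in\Omega$, and $\kappa$ would be constant. So $n_a=1$ and $x_i=c_{a,1}$. Let $Y_b=\{\eta\in\mu_n\mid\kappa_0(\eta^{-1})=b\}$. Formula~(\ref{eq:recover}) gives $Z_b(x)=x_iY_b$, and therefore
\[u_b(x;t)=g_b(x_it)\qquad\text{where}\qquad g_b(t)=\prod_{\eta\in Y_b}(1+\rho\eta t).\]
The polynomial $g_b$ has degree $m_b$, and $\prod_bg_b=1-(-\rho t)^n$. Thus $\phi$ is of projective type.
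\end{proof}

\section{Fixed points}\label{sec:fixed}
In this section we calculate Lefschetz numbers, and then assemble the proofs of the results stated in the introduction. We say that $F_\KK(\bn)$ is \emph{admissible} if the $n_a$ are distinct and, when $\KK\neq\HH$, at most one of them is odd.

\subsection{Maps without fixed points}
We first recall why admissibility is necessary.

\begin{lem}[{\cite{GH82}}]\label{lem:necessary}
A flag manifold which is not admissible has a self-map without fixed points.
\end{lem}
\begin{proof}
If $n_a=n_b$ with $a\neq b$, exchange $V_a$ and $V_b$. Otherwise $\KK$ is $\R$ or $\CC$ and at least two of the $n_a$ are odd. Choose an orthogonal decomposition $\KK^n=U\oplus L$ with $\dim U$ even and $\dim L\leq 1$. There is an isometry $J$ of $\KK^n$, conjugate linear if $\KK=\CC$, which preserves both summands and satisfies $J^2=-1$ on $U$ and $J^2=1$ on $L$. A $J$-invariant subspace is the sum of its intersections with $U$ and $L$, and the first of these has even dimension. A flag fixed by $J$ therefore has at most one summand of odd dimension, so $J$ acts on $F_\KK(\bn)$ without fixed points.
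\end{proof}

\subsection{Endomorphisms of trace zero}
For the next three subsections let $X=F_\KK(\bn)$ be admissible. If $\KK=\CC$ or $\HH$, set $\bfm=\bn$. If $\KK=\R$, let $\bfm$ consist of the non-zero numbers among the $m_a=\lfloor n_a/2\rfloor$. Write $m$ for the sum of $\bfm$. Borel's calculations~\cite{Borel} give an isomorphism of torsion free rings
\begin{equation}\label{eq:borel}
H^*(X;\Z[\tfrac12])\cong A(\bfm;\Z[\tfrac12]).
\end{equation}
When $\KK=\R$ or $\HH$, weight $j$ corresponds to degree $4j$, and $c_a(t)$ is the real or symplectic Pontryagin polynomial of the $a$th tautological bundle $\xi_a$. We choose signs so that its formal roots are squares of classes of degree two. In the real case,~(\ref{eq:borel}) is obtained from the cohomology of the oriented flag manifold by taking invariants under the deck transformations, and it uses the assumption that at most one $n_a$ is odd.

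If $\bfm$ has a single entry, then the right hand side of~(\ref{eq:borel}) is $\Z[\frac12]$. We set this case aside until Section~\ref{sec:proofs}. The rational cohomology of $X$ lies in even degrees, so the Lefschetz number of a self-map $f$ is the trace of $f^*$ on $A(\bfm;\Q)$.

For an endomorphism of Adams type, $\pi$ is a surjection from a finite set to itself. It is therefore a permutation, and $m_{\pi(a)}=m_a$ for all $a$.

\begin{lem}\label{lem:trace}
Let $\phi$ be an endomorphism of $A(\bfm;\Q)$ of Adams or projective type whose trace is zero. Then one of the following holds:
\begin{enumerate}[(a)]
\item $\phi$ is of Adams type with $\lambda=-1$, and if $\pi$ is the identity then at least two of the $m_a$ are odd;
\item $\phi$ is of projective type, $m$ is even, and $\phi(c_{a,1})=-c_{a,1}$ for some $a$ with $m_a=1$;
\item $\phi$ is of Adams type with $\lambda=1$, and $\pi$ is not the identity.
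\end{enumerate}
\end{lem}
\begin{proof}
An endomorphism of projective type has image in the subring $\Q[y]/(y^m)$ generated by $y=c_{a,1}$, and $\phi(y)=\mu y$ for some $\mu\in\Q$. Its trace is $1+\mu+\cdots+\mu^{m-1}$. This vanishes only if $\mu=-1$ and $m$ is even.

For an endomorphism of Adams type the trace is $P(\lambda)$, where the polynomial $P(t)$ is the graded trace of the corresponding permutation of the Chern polynomials. The $m$ defining relations of $A(\bfm;\Q)$ form a regular sequence and are fixed by this permutation. The Koszul resolution therefore gives
\[P(t)\prod_{j\geq1}\det(1-t^j\pi_j)=\prod_{j=1}^m(1-t^j),\]
where $\pi_j$ is the induced permutation matrix on the generators of weight $j$. So the only possible rational roots of $P$ are $\pm1$. If $\pi$ is the identity, then $P(1)=\dim A(\bfm;\Q)$, and $P$ vanishes at $-1$ to order $\lfloor m/2\rfloor-\sum_a\lfloor m_a/2\rfloor$. This order is positive only if at least two of the $m_a$ are odd.
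\end{proof}

\subsection{A Steenrod operation}
The classical argument for quaternionic projective spaces excludes the first two cases.

\begin{lem}\label{lem:steenrod}
Let $\KK=\R$ or $\HH$, and suppose that $m\geq 3$. No self-map $f$ of $X$ induces an endomorphism as in (a) or (b) of Lemma~\ref{lem:trace}.
\end{lem}
\begin{proof}
Let $s_{a,j}$ be the $j$th power sum of the formal roots of $c_a(t)$. In either case there are indices $a$ and $b$ with
\[f^*s_{a,1}=-s_{b,1}\qquad\text{and}\qquad f^*s_{a,2}=s_{b,2}.\]
By~(\ref{eq:borel}) these equations hold over $\Z[\frac12]$, and hence modulo $3$. As the formal roots are squares of classes of degree two, the first Steenrod power at the prime $3$ satisfies $\mathcal{P}^1s_{a,1}=2s_{a,2}$. Naturality gives $2s_{b,2}=-2s_{b,2}$, so that $s_{b,2}$ is zero modulo $3$.

On the other hand, $s_{b,2}\in A(\bfm;\mathbb{F}_3)$ is pulled back from $H^*(\Gr_{m_b}(\CC^m);\mathbb{F}_3)$, and this pullback is injective by the Leray-Hirsch theorem. In the Grassmannian it is the difference of the Schur classes of the partitions $(2)$ and $(1,1)$. Those Schur classes whose partitions fit in an $m_b\times(m-m_b)$ rectangle form a basis, and the others are zero. Since $m\geq 3$, at least one of the two partitions fits, which is a contradiction.
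\end{proof}

\subsection{Euler classes}
Case (c) is relevant only when $\KK=\R$ and $\bn$ has entries $2k$ and $2k+1$. The Pontryagin classes of the corresponding bundles are exchanged by an automorphism of the cohomology ring. We distinguish them by using the square root provided by an Euler class.

\begin{lem}\label{lem:euler}
Let $\KK=\R$, and suppose that $m\geq 3$, $n_a=2k$ and $n_b=2k+1$. No self-map $f$ of $X$ satisfies $f^*p_k(\xi_a)=p_k(\xi_b)$ in rational cohomology.
\end{lem}
\begin{proof}
We have $n=2m+1$. As $2k\leq m$ and $m\geq 3$, we also have $k\leq m-2$. Write
\[C_m=H^*(SO(2m+1)/T)=\CC[x_1,\ldots,x_m]/\big(e_j(x_1^2,\ldots,x_m^2)\mid 1\leq j\leq m\big),\]
and note that $C_m/(x_1)\cong C_{m-1}$. The manifold
\[Y=SO(2m+1)/\big(SO(3)\times SO(2)^{m-1}\big)\]
is simply connected, and $H^*(Y)$ is the subring of $C_m$ fixed by $x_1\mapsto-x_1$. There is a projection $Y\to X$ along which $\xi_b$ pulls back to the sum of the tautological bundle of rank three and $k-1$ of the plane bundles. Thus $p_k(\xi_b)$ pulls back to $x_1^2w^2$, where $w=x_2\cdots x_k$.

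Suppose that $f$ exists. The pullback of $f^*\xi_a$ to $Y$ is orientable, and its Euler class $z$ satisfies
\[z^2=x_1^2w^2.\]
The image of $z$ in $C_{m-1}$ has square zero. Since $2k<2(m-1)$, Remark~\ref{rem:values} shows that this image is zero, so $z$ is divisible by $x_1$. Averaging over $x_1\mapsto -x_1$, we obtain $z=x_1^2z'$ with $z'$ of weight $k-2$, where $z'=0$ if $k=1$. Therefore
\[x_1^2\big(w^2-x_1^2z'^2\big)=0\]
in weight $2k<2m$. The function $x_1$ has no zeros on the Coxeter orbit, so $w^2=x_1^2z'^2$ by Remark~\ref{rem:values}. Hence $w^2=0$ in $C_{m-1}$. This is impossible, because $w^2$ is a monomial of weight less than $2(m-1)$, and monomials are non-zero on the Coxeter orbit by Example~\ref{eg:orbits}.
\end{proof}

\begin{lem}\label{lem:small}
Every self-map of $F_\R(2,3)$ has positive Lefschetz number.
\end{lem}
\begin{proof}
The rational cohomology is $\Q[p]/(p^2)$, where $p$ is the Pontryagin class of the plane bundle $\xi_1$. Write $f^*p=\lambda p$. The double cover $SO(5)/(SO(2)\times SO(3))$ is simply connected with rational cohomology $\Q[x]/(x^4)$, and $p$ pulls back to $x^2$. The pullback of $f^*\xi_1$ has Euler class $cx$ for some $c\in\Q$. Therefore $\lambda=c^2$, and the Lefschetz number is $1+c^2$.
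\end{proof}

\subsection{Proofs of the theorems}\label{sec:proofs}
We can now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:coxeter}]
The largest weight of a generator of $H^*BG'$ is the Coxeter number of $G'$. So this follows from Proposition~\ref{prop:vanishing} after extending coefficients to $\CC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extend coefficients to $\CC$. Proposition~\ref{prop:vanishing} for $G=U(n)$ and $G'=U(m)$ shows that $m=n$. Proposition~\ref{prop:complex} then shows that $\phi$ has one of the two stated forms, with complex parameters.

If $\phi$ is of Adams type, then $\phi(c'_{b,1})=\lambda\sum_{\pi(a)=b}c_{a,1}$. The sum is over a non-empty proper subset of the indices, so it is a non-zero rational class, and hence $\lambda\in\Bbbk$. If $n_a=1$, then $c_{a,1}$ generates a copy of the cohomology of $\CC P^{n-1}$, so that $c_{a,1}^{n-1}\neq0$ and $c_{a,1}^n=0$. As $m_b<n$, the first of these facts shows that $g_b\in\Bbbk[t]$ when $\phi$ is of projective type. The second shows that the formula in (2) respects the defining relations, and this is clear for the formula in (1).
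\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grassmannian}]
If $k=1$ or $k=n-1$, the ring is generated by one class of weight one and the result is immediate. Otherwise there are no endomorphisms of projective type, and we apply Theorem~\ref{thm:main}. The trivial endomorphism is the case $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fpp}]
By Lemma~\ref{lem:necessary} and the Lefschetz fixed point theorem, it suffices to show that a self-map $f$ of an admissible flag manifold $X$ has non-zero Lefschetz number. If $f^*$ is trivial on rational cohomology, as is automatic when $\bfm$ has a single entry, this number is $1$. Otherwise, by Theorem~\ref{thm:main}, we need only exclude the three cases of Lemma~\ref{lem:trace}.

Let $\KK=\CC$. The $n_a$ are distinct, so $\pi$ is the identity for any endomorphism of Adams type, and (c) cannot occur. Since at most one $n_a$ is odd, neither can (a). If some $n_a=1$, then all the other entries are even and $m$ is odd, which excludes (b).

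Let $\KK=\HH$. Again (c) cannot occur. As the $n_a$ are distinct we have $m\geq3$, so Lemma~\ref{lem:steenrod} excludes (a) and (b).

Finally, let $\KK=\R$. If $m=2$, then admissibility forces $\bn=(2,3)$ up to order, and Lemma~\ref{lem:small} applies. If $m\geq 3$, then Lemma~\ref{lem:steenrod} excludes (a) and (b). In case (c), the permutation $\pi$ must exchange two indices $a$ and $b$ with $n_a=2k$ and $n_b=2k+1$. Then $f^*p_k(\xi_a)=p_k(\xi_b)$, contrary to Lemma~\ref{lem:euler}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:four}}\label{sec:appendix}
We keep the notation of Section~\ref{sec:classification}, with $n=4$ and $\phi$ defined over $\R$. We fix $b$ and abbreviate $q_{b,j}$ to $q_j$.

\begin{proof}
The function $q_0$ is constant, $q_1$ is the restriction of a linear form, and $q_3=\overline{q_1}$. These are all additive, so by~(\ref{eq:fourier}) it is enough to show that $q_2$ is additive.

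The generators of $H^*BH'$ have weight less than $4$, so the lift $\widetilde\phi$ is unique, and is defined over $\R$. Hence $\nu=\rho^4$ is real, and $\rho^2$ is either real or purely imaginary. Moreover $\rho^2q_2$ is the restriction of a quadratic form with real coefficients.

For each of the three pairings $P=\{\{i,j\},\{k,l\}\}$ of the indices, put $y_P=x_ix_j+x_kx_l$. On $\Omega$ we have $(x_i+x_j)^2=(x_k+x_l)^2$, so $x_ix_j-x_kx_l$ is a real linear combination of squares of coordinates. We may therefore write
\begin{equation}\label{eq:quadratic}
\rho^2q_2=\sum_i\alpha_ix_i^2+\sum_P\beta_Py_P
\end{equation}
on $\Omega$, with real $\alpha_i$ and $\beta_P$. Let $\Omega_P$ be the set of points for which $P$ pairs each coordinate with its negative. These three sets partition $\Omega$. At a point of $\Omega_P$ we have $y_P=0$, while the other two pairings $P'$ and $P''$ give the values $2\sqrt{-1}$ and $-2\sqrt{-1}$ in some order. So the first sum in~(\ref{eq:quadratic}) takes real values and the second takes purely imaginary values. The function $q_2$ is real by~(\ref{eq:fourier}).

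If $\rho^2$ is real, it follows that the second sum vanishes, and $q_2$ is additive. Suppose that $\rho^2$ is purely imaginary. We will show that $q_2=0$. The first sum now vanishes, so $|q_2|$ is constant on $\Omega_P$ with value
\[\delta_P=2|\rho|^{-2}\,|\beta_{P'}-\beta_{P''}|.\]
As the $\beta_P$ are real, one of the three numbers $\delta_P$ is the sum of the other two.

If $m_b$ is $1$ or $3$, then $|q_2|=1$ everywhere, which is incompatible with this. So $m_b=2$. At each point $x$, either the two elements of $Z_b(x)$ are negatives of one another, in which case $q_1(x)=0$ and $|q_2(x)|=2$, or they are not, in which case $q_1(x)\neq0$ and $q_2(x)=0$. If $q_2$ is not identically zero, the numbers $\delta_P$ must be $2,2,0$. Then $q_1$ vanishes on two of the sets $\Omega_P$ but not on the third. However, $\Omega_P$ spans the plane $x_i+x_j=x_k+x_l=0$, and any two of these planes span the hyperplane $x_1+x_2+x_3+x_4=0$, which contains $\Omega$. As $q_1$ is linear, this is a contradiction.
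\end{proof}

\begin{thebibliography}{EFP11}

\bibitem[Bor53]{Borel}
A.~Borel.
\newblock Sur la cohomologie des espaces fibr\'es principaux et des espaces homog\`enes de groupes de Lie compacts.
\newblock {\em Ann. of Math. (2)}, 57:115--207, 1953.

\bibitem[BH83]{BrewsterHomer}
S.~Brewster and W.~Homer.
\newblock Rational automorphisms of Grassmann manifolds.
\newblock {\em Proc. Amer. Math. Soc.}, 88:181--183, 1983.

\bibitem[CS14]{ChakrabortySankaran}
P.~Chakraborty and P.~Sankaran.
\newblock Maps between certain complex Grassmann manifolds.
\newblock {\em Topology Appl.}, 170:119--123, 2014.

\bibitem[DZ00]{DuanZhao}
H.~Duan and X.~Zhao.
\newblock The classification of cohomology endomorphisms of certain flag manifolds.
\newblock {\em Pacific J. Math.}, 192:93--102, 2000.

\bibitem[EFP11]{EFP}
D.~Ellis, E.~Friedgut, and H.~Pilpel.
\newblock Intersecting families of permutations.
\newblock {\em J. Amer. Math. Soc.}, 24:649--682, 2011.

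\bibitem[GS84]{GarsiaStanton}
A.~M. Garsia and D.~Stanton.
\newblock Group actions on Stanley-Reisner rings and invariants of permutation groups.
\newblock {\em Adv. Math.}, 51:107--201, 1984.

\bibitem[GH78]{GH78}
H.~Glover and W.~Homer.
\newblock Endomorphisms of the cohomology ring of finite Grassmann manifolds.
\newblock In {\em Geometric applications of homotopy theory I}, volume 657 of {\em Lecture Notes in Math.}, pages 170--193. Springer, 1978.

\bibitem[GH81]{GH81}
H.~Glover and W.~Homer.
\newblock Self-maps of flag manifolds.
\newblock {\em Trans. Amer. Math. Soc.}, 267:423--434, 1981.

\bibitem[GH82]{GH82}
H.~Glover and W.~Homer.
\newblock Fixed points on flag manifolds.
\newblock {\em Pacific J. Math.}, 101:303--306, 1982.

\bibitem[Hof84]{Hoffman}
M.~Hoffman.
\newblock Endomorphisms of the cohomology of complex Grassmannians.
\newblock {\em Trans. Amer. Math. Soc.}, 281:745--760, 1984.

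\bibitem[Hum90]{Humphreys}
J.~E. Humphreys.
\newblock {\em Reflection groups and Coxeter groups}.
\newblock Cambridge University Press, 1990.

\bibitem[O'N74]{ONeill}
L.~S. O'Neill.
\newblock {\em On the fixed point property for Grassmann manifolds}.
\newblock PhD thesis, Ohio State University, 1974.

\bibitem[Pap86]{Papadima}
S.~Papadima.
\newblock Rigidity properties of compact Lie groups modulo maximal tori.
\newblock {\em Math. Ann.}, 275:637--652, 1986.

\bibitem[Pos05]{Postnikov}
A.~Postnikov.
\newblock Affine approach to quantum Schubert calculus.
\newblock {\em Duke Math. J.}, 128:473--509, 2005.

\bibitem[RT03]{ReinerTudose}
V.~Reiner and G.~Tudose.
\newblock Conjectures on the cohomology of the Grassmannian.
\newblock Preprint, arXiv:math/0309281, 2003.

\bibitem[Sch03]{Schrijver}
A.~Schrijver.
\newblock {\em Combinatorial optimization: polyhedra and efficiency}.
\newblock Springer, 2003.

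\bibitem[ST87a]{STaut}
H.~Shiga and M.~Tezuka.
\newblock Cohomology automorphisms of some homogeneous spaces.
\newblock {\em Topology Appl.}, 25:143--150, 1987.

\bibitem[ST87b]{STfib}
H.~Shiga and M.~Tezuka.
\newblock Rational fibrations, homogeneous spaces with positive Euler characteristics and Jacobians.
\newblock {\em Ann. Inst. Fourier}, 37:81--106, 1987.

\bibitem[ST97]{SiebertTian}
B.~Siebert and G.~Tian.
\newblock On quantum cohomology rings of Fano manifolds and a formula of Vafa and Intriligator.
\newblock {\em Asian J. Math.}, 1:679--695, 1997.

\bibitem[Spr74]{Springer}
T.~A. Springer.
\newblock Regular elements of finite reflection groups.
\newblock {\em Invent. Math.}, 25:159--198, 1974.

\bibitem[Wil22]{Williamson}
J.~Williamson.
\newblock Algebraic models of change of groups functors in (co)free rational equivariant spectra.
\newblock {\em J. Pure Appl. Algebra}, 226, 2022.

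\end{thebibliography}
\end{document}
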